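\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\Mt}{\widetilde M}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\slk}{\operatorname{sl}}
\newcommand{\ind}{\operatorname{ind}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Contractible Reeb orbits in dimension three]{The Hofer--Zehnder conjecture for contractible Reeb orbits of universally tight contact three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

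\begin{abstract}
Consider a Reeb flow on a closed universally tight contact three-manifold with infinite fundamental group, and assume that its contractible orbits are nondegenerate. We prove that either there are infinitely many geometrically distinct contractible orbits, or their number is the minimum dictated by the prime decomposition. Thus there are none or infinitely many on an aspherical manifold, and there are infinitely many on $S^1\times S^2$. The central step is a linking estimate in embedded contact homology, which forces the holomorphic planes asymptotic to an index-$2$ orbit to come in opposite pairs.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

Hofer and Zehnder \cite{HZ} conjectured that a Hamiltonian diffeomorphism with more fixed points than the topology requires has infinitely many periodic points. The model case is the theorem of Franks \cite{Fr} on the two-sphere, and Shelukhin \cite{Sh} proved a homological version on a class of manifolds that includes complex projective spaces. In the broad reading of Ginzburg and G\"urel \cite{GG}, one unnecessary closed orbit of a Hamiltonian system should force infinitely many; see \cite{CGG} for Reeb flows on spheres.

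For three-dimensional Reeb flows, the count of \emph{all} closed orbits is now understood. The following theorem was preceded by the partial results in \cite{HWZ03,CHP,CDR,CHHL2}.

\begin{theorem}[Cristofaro-Gardiner--Edtmair \cite{CE}; Cristofaro-Gardiner--Hryniewicz--Hutchings--Liu \cite{CHHL1}]\label{thm:two}
A Reeb flow on a closed connected three-manifold $M$ has two or infinitely many simple closed orbits. If it has two, then $M$ is the three-sphere or a lens space.
\end{theorem}

When $\pi_1(M)$ is infinite, Theorem \ref{thm:two} says nothing about contractible orbits, which are the ones usually counted in the Hamiltonian setting. An Anosov Reeb flow has none. Hofer \cite{Ho} proved that one exists if $\pi_2(M)\neq 0$, and Cioba and Wendl \cite{CW} showed that, for nondegenerate forms, it can be taken to be unknotted and of index $2$. The Hofer--Zehnder principle predicts that a contractible orbit beyond those required by $\pi_2(M)$ forces infinitely many contractible orbits. Our purpose is to prove this for universally tight contact structures, that is, for those whose lift to the universal cover is tight.

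Two closed orbits are geometrically distinct if they have different images. Counting geometrically distinct contractible orbits is the same as counting the simple orbits that have finite order in $\pi_1(M)$.

\begin{theorem}\label{main}
Let $(M,\xi=\ker\lambda)$ be a closed connected universally tight contact three-manifold with infinite fundamental group. Assume that all contractible Reeb orbits of $\lambda$, including iterated ones, are nondegenerate, and that only finitely many of them are geometrically distinct. Then the following assertions hold.
\begin{itemize}
\item[(i)] There are closed aspherical manifolds $M_1,\dots,M_k$, with $k\geq1$, and integers $l,m\geq0$ such that
$$
M\cong M_1\#\cdots\#M_k\ \#\ l\,(S^1\times S^2)\ \#\ m\,\RP^3 .
$$
\item[(ii)] There are exactly $k-1+l+m$ geometrically distinct contractible orbits, and all of them are hyperbolic.
\item[(iii)] Among the underlying simple orbits, $k-1+l$ are index-$2$ equators of embedded spheres and $m$ are lines in embedded projective planes. These surfaces are pairwise disjoint and transverse to the flow away from the orbits, and they cut $M$ into punctured copies of $M_1,\dots,M_k$.
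\end{itemize}
\end{theorem}

No assumption is made on the non-contractible orbits, on the Conley--Zehnder indices, on the invariant manifolds, or on the existence of a filling. The spheres in (iii) are of the kind created by contact connected sums, see \cite{FS}. For irreducible manifolds we obtain the following extension of the two-or-infinity dichotomy.

\begin{cor}\label{cor1}
Let $(M,\ker\lambda)$ be closed, connected, irreducible and universally tight, and assume that the contractible orbits of $\lambda$ are nondegenerate. Then the number of geometrically distinct contractible orbits is zero, two or infinite. If $M$ is aspherical, it is zero or infinite.
\end{cor}

\begin{cor}\label{cor2}
Let $(M,\ker\lambda)$ be closed, connected and universally tight, with $\pi_1(M)$ infinite, and assume that the contractible orbits of $\lambda$ are nondegenerate. Suppose that $M$ has no aspherical prime summand, or that some prime summand has finite fundamental group of order at least $3$. Then there are infinitely many geometrically distinct contractible orbits.
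\end{cor}

Corollary \ref{cor2} covers the tight $S^1\times S^2$ and $\RP^3\#\RP^3$. The latter is a regularized energy level of the planar circular restricted three-body problem slightly above the first critical value \cite{AFKP}. Corollary \ref{cor1} bears on a question of Colin and Honda \cite[Problem 3.22]{CH}, who ask whether every universally tight contact structure on an aspherical manifold admits a form without contractible orbits. It shows that a form with finitely many nondegenerate ones is enough. We do not answer their question. Nor do we treat degenerate contractible orbits, or contact structures that are not universally tight.

The difficulty is that the orbits to be counted live in the universal cover $\Mt$. There the flow has no recurrence, and a closed orbit may be linked with its own translates. We first rule out elliptic orbits by surface dynamics. We then close up large compact pieces of $\Mt$ to the tight three-sphere, where embedded contact homology is available. If an index-$2$ orbit bounded only one holomorphic plane, the non-vanishing of the contact class would produce arbitrarily long chains of holomorphic curves. Any two curves in such a chain contribute positively to an intersection pairing, so the total for $n$ curves grows like $n^2$. On the other hand, the finiteness assumption bounds this total linearly in $n$. Hence a second plane exists, and the two planes form a sphere. The $U$-map shows that such spheres cannot enclose a compact region. Finally, a family of planes in a cobordism shows that a closed orbit which is not the equator of such a sphere is enclosed by them.

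Several ingredients come from earlier work. That a closed orbit can be detected by filling a surface with holomorphic curves goes back to \cite{Ho,EH,HWZ96}; we use the version with planes in a trivial cobordism due to Cioba and Wendl \cite{CW}. Leaves approaching an index-$2$ orbit from opposite sides appear in the foliations of \cite{HWZ03}. For weakly convex forms with suitable fillings, de Oliveira and Salom\~ao \cite{OS} obtained the opposite plane, and they cancelled boundary points of moduli spaces by exchanging the two planes. We use this exchange in Section \ref{sec:sweep}. The filtration of embedded contact homology by linking numbers is due to Hutchings \cite{Hu16}, and the splitting of the chain complex along an index-$2$ orbit is similar to the one in Wang's connected sum formula \cite{Wa}. Satellites forced by a mismatch of rotation numbers were studied in \cite{An,HMS}.

Section \ref{sec:basics} fixes notation and collects the facts we need on holomorphic curves and embedded contact homology. Section \ref{sec:elliptic} excludes elliptic orbits, and Section \ref{sec:closures} prepares the passage from $\Mt$ to $S^3$. The second plane is found in Section \ref{sec:second}. Section \ref{sec:indep} shows that the resulting spheres are homologically independent, and Section \ref{sec:sweep} shows that they generate. The main results are proved in Section \ref{sec:proofs}.

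\section{Basics}\label{sec:basics}

\subsection{Reeb flows on the universal cover}
Until the end of the proof of Theorem \ref{main}, we assume its hypotheses. Put $G=\pi_1(M)$. Lifts to $\Mt$ of objects on $M$ are denoted by the same letters, and distances refer to a $G$-invariant metric. Let $\P$ be the set of simple closed orbits in $\Mt$. The quotient $\P/G$ is the set of geometrically distinct contractible orbits in $M$, so it is finite. In particular, a compact subset of $\Mt$ meets only finitely many elements of $\P$.

We use two consequences of geometrization. First, $G$ is residually finite \cite{He}, so every compact subset of $\Mt$ embeds in a finite cover of $M$. Second, every compact subset of $\Mt$ lies in the interior of a \emph{punctured sphere} $K\subset\Mt$, meaning a copy of $S^3$ minus finitely many open balls. Make $\partial K$ convex and fill it with standard balls. The result is tight \cite{Co}, so by \cite{El92} the contact manifold $(K,\xi)$ embeds in the standard contact $S^3$.

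Let $Y$ be either $\Mt$ or the standard $S^3$, with any contact form for its contact structure whose closed orbits are nondegenerate. Fix a trivialization of $\xi$ over $Y$. Winding numbers, self-linking numbers $\slk$, rotation numbers $\rho$ and Conley--Zehnder indices $\mu$ refer to this trivialization. They do not depend on its choice, because $Y$ is simply connected. If $\gamma$ is hyperbolic, then $\mu(\gamma^d)=2d\rho(\gamma)$. For simple orbits define
$$
Q(\gamma,\gamma')=\lk(\gamma,\gamma')\quad(\gamma\neq\gamma'),\qquad Q(\gamma,\gamma)=\slk(\gamma)+\rho(\gamma).
$$
Thus $Q(\gamma,\gamma)$ is the rotation number in the Seifert framing. An \emph{orbit set} is a finite formal product of simple orbits, and we extend $Q$ bilinearly to orbit sets. The \emph{action} of an orbit set is its total period.

\subsection{Holomorphic curves and linking numbers}
An almost complex structure $J$ on $\R\times Y$ is \emph{compatible} if it is $\R$-invariant, sends $\partial_a$ to the Reeb vector field, and restricts to a $d\lambda$-compatible complex structure on $\xi$. All curves are non-constant and have finite energy. The orbit sets formed by the positive and negative ends of a curve $u$ are denoted by $u^+$ and $u^-$, and $Z_\gamma=\R\times\gamma$ is the trivial cylinder. The Fredholm index $\ind(u)$ is $-\chi(u)$ plus the indices $\mu$ of the positive ends minus those of the negative ends.

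We recall the asymptotic results of \cite{HWZ95,Si08}. An end at $\gamma^d$ that does not cover $Z_\gamma$ is governed by an eigenfunction of the asymptotic operator. The same is true of the difference between two distinct ends of the same sign at $\gamma^d$. The winding number of this eigenfunction is at most $d\rho(\gamma)$ at a positive end, and at least $d\rho(\gamma)$ at a negative end. The end of a plane has winding number at least $1$. Equality holds precisely when the plane projects to an immersion transverse to the flow.

Let $u$ be somewhere injective, and let $\zeta_\pm$ be the transverse links $u\cap(\{\pm a\}\times Y)$ for $a$ large. The adjunction formula \cite{Hu14,Si11} takes the form
\begin{equation}\label{eq:adj}
\slk(\zeta_+)-\slk(\zeta_-)=-\chi(u)+2\delta(u),
\end{equation}
where $\delta(u)\geq0$ vanishes exactly when $u$ is embedded. For two curves we put
$$
\langle u,v\rangle=Q(u^+,v^+)-Q(u^-,v^-).
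$$

We also consider cobordisms between two forms $\lambda_+=e^g\lambda_-$ and $\lambda_-$, with $g>0$. By this we mean $(\R\times Y,d(e^a\lambda_-))$ with a compatible almost complex structure that is cylindrical for $\lambda_+$ on $\{a\geq g\}$ and cylindrical for $\lambda_-$ on $\{a\leq0\}$. If finitely many knots $\gamma$ are orbits of both forms, the symplectic cylinders $Z_\gamma$ can be made holomorphic. Formula \eqref{eq:adj} and the next lemma also hold in cobordisms, provided that $Q$ is computed with $\lambda_\pm$ at the respective end.

\begin{lemma}\label{lem:int}
Let $u$ and $v$ be distinct connected somewhere injective curves. Assume that $v=Z_\gamma$, or that any two ends of $u$ and $v$ with the same sign and the same underlying orbit are both simple. Then their intersection number satisfies $0\leq u\cdot v\leq\langle u,v\rangle$.
\end{lemma}

\begin{proof}
The first inequality is positivity of intersections. The number $u\cdot v$ is the linking number of the two curves at a high level minus their linking number at a low level. Ends at different orbits contribute the corresponding terms of $Q$. An end of $u$ at $\gamma^d$ and a simple end of $v$ at $\gamma$ have linking number $d\slk(\gamma)+w$, where $w$ is the winding number of their difference. This is at most $d\,Q(\gamma,\gamma)$ at the top and at least $d\,Q(\gamma,\gamma)$ at the bottom.
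\end{proof}

\begin{definition}
A neck orbit is a simple hyperbolic orbit $h$ with $\mu(h)=2$ and $\slk(h)=-1$ that is the asymptotic limit of a holomorphic plane.
\end{definition}

A neck orbit satisfies $Q(h,h)=0$. Its asymptotic operator has exactly one negative eigenvalue of winding number $1$, and this eigenvalue is simple. Hence a simple positive end at $h$ with winding number $1$ has one of two opposite \emph{directions}, given by the sign of its leading coefficient.

\begin{lemma}\label{lem:neck}
Let $h$ be a neck orbit, and let $P$ be a plane in the symplectization asymptotic to $h$.
\begin{itemize}
\item[(i)] The plane $P$ is embedded and Fredholm regular. It projects to an embedded open disk that is disjoint from $h$ and transverse to the flow. Every orbit $\gamma$ satisfies $Q(\gamma,h)\geq0$.
\item[(ii)] Let $u\neq Z_h$ be a connected curve with exactly one positive end at $h$, which is simple, and with $Q(u^+,h)=0$. Then this end has a direction. If it is the direction of $P$, then $u$ is a translate of $P$.
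\item[(iii)] Let $u$ and $v$ be as in {\rm(ii)}, with only simple ends and with the same direction at $h$. If they are not translates of each other, then $\langle u,v\rangle\geq1$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:adj}, $P$ is embedded. An immersed plane of index $1$ is regular by automatic transversality \cite{We}. The winding number of $P$ lies between $1$ and $\rho(h)=1$, so its projection is an immersion transverse to the flow. Since $\langle P,P\rangle=\langle P,Z_h\rangle=0$, Lemma \ref{lem:int} shows that $P$ misses $Z_h$ and its own translates. Moreover $Q(\gamma,h)=\langle P,Z_\gamma\rangle\geq0$. This proves (i).

A curve $u$ as in (ii) is somewhere injective, and $0\leq u\cdot Z_h\leq-Q(u^-,h)\leq0$. Equality in Lemma \ref{lem:int} forces the winding number at $h$ to be $1$, so the end has a direction.

Now let $u$ and $v$ have the same direction and not be translates. Translate $v$ so that the two leading coefficients at $h$ agree. The difference of the two ends is then governed by a smaller eigenvalue, whose winding number is at most $0$. The proof of Lemma \ref{lem:int} therefore gives $0\leq u\cdot v\leq\langle u,v\rangle-1$. This proves (iii). It also applies to $v=P$ and any $u$ as in (ii), and completes (ii) because $\langle u,P\rangle=0$.
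\end{proof}

So, up to translation, at most two planes are asymptotic to $h$. If there are two, they have opposite directions and disjoint projections. Together with $h$, these projections form an embedded $C^1$ sphere, see \cite{FS}, which we denote by $\Sigma_h$. By Lemma \ref{lem:int}, the spheres of two distinct neck orbits with $\lk(h,h')=0$ are disjoint.

\subsection{Embedded contact homology}
Consider a nondegenerate form on the standard $S^3$ and a generic compatible $J$. The ECH chain complex is the vector space over $\Z/2$ generated by the orbit sets in which hyperbolic orbits have multiplicity one. We need the following facts, for which we refer to \cite{Hu14}; see also \cite{HT07} for (E1), \cite{Hu11} for (E3), and \cite{HT13,Hu16} for (E4).

\begin{itemize}
\item[(E1)] The differential $\partial$ counts holomorphic currents of ECH index $1$ modulo translation, and $\partial^2=0$. Each such current consists of one connected embedded curve of Fredholm index $1$ together with trivial cylinders. If $P$ is a plane asymptotic to a neck orbit $h$, and $\alpha$ is a generator not containing $h$ with $Q(\alpha,h)=0$, then $P$ together with the trivial cylinders over $\alpha$ has ECH index $1$.
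\item[(E2)] A generic point $z\in S^3$ defines a chain map $U$. Each current counted by $U$ consists of one connected, somewhere injective, non-trivial curve through $(0,z)$ together with trivial cylinders.
\item[(E3)] The empty set is a cycle that is not a boundary. Suppose that the form is induced on the boundary of a star-shaped domain contained in the ellipsoid $\{\pi|z_1|^2/a+\pi|z_2|^2/b\leq1\}$. Then, for any integer $n\geq1$ and any $L>na$, there is a cycle $x$ whose generators have action less than $L$ and which satisfies $U^n[x]=[\emptyset]$.
\item[(E4)] A cobordism between two such forms, with generic almost complex structures at its ends, induces an isomorphism on homology that commutes with $U$. Below any given action, this isomorphism is induced by a chain map $\Phi$. If $\beta$ occurs in $\Phi\alpha$, then there is a broken holomorphic current from $\alpha$ to $\beta$.
\end{itemize}

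By Lemmas \ref{lem:int} and \ref{lem:neck}, the generators $\alpha$ with $Q(\alpha,h)=0$, for a given neck orbit $h$, span a subcomplex. This subcomplex is preserved by $U$.

\section{Ruling out elliptic orbits}\label{sec:elliptic}

This section relies on two theorems.

\begin{theorem}[Cristofaro-Gardiner--Edtmair {\cite[Theorem 1]{CE}}]\label{thm:birk}
Every Reeb flow on a closed three-manifold has a Birkhoff section. This is a compact immersed surface whose boundary covers closed orbits, whose interior is embedded and transverse to the flow, and which every trajectory meets in the future and in the past.
\end{theorem}

\begin{theorem}[Ker\'ekj\'art\'o, Carter, Guillou; see \cite{Ca,Gu}]\label{thm:PB}
Consider a homeomorphism of the closed annulus that is isotopic to the identity. Suppose that some lift to the strip moves the two boundary lines in opposite directions and has no fixed point. Then some essential simple closed curve is disjoint from its image.
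\end{theorem}

\begin{prop}\label{prop:hyp}
Every orbit in $\P$ is hyperbolic.
\end{prop}

\begin{proof}
Suppose that $e\subset M$ is a simple elliptic orbit of finite order. All its contractible iterates are nondegenerate, so its rotation number is irrational. Let $B$ be a connected Birkhoff section. Let $L$ be a finite union of closed orbits that contains $\partial B$ and all orbits of finite order. By Theorem \ref{thm:two}, we may assume that $L$ has at least three components. The surface $F=B\setminus L$ then has at least three ends, so it carries a hyperbolic metric of finite area. The flow on $M\setminus L$ is a suspension of the return map $f\colon F\to F$, which preserves the finite area form $d\lambda|_F$.

Blowing up $e$ replaces a neighborhood of $e$ by a collar $T^2\times[0,\epsilon)$. In suitable coordinates, the flow on $T^2\times\{0\}$ is linear with irrational slope. Let $E$ be an end of $F$ at $e$, and let $c\in\pi_1(T^2)$ be the primitive class of its core. Consider the covering of $M\setminus L$ associated with $\langle c\rangle$. The orbit space of the lifted flow is the annulus $A=\mathbb H^2/\langle c\rangle$, which covers $F$. A generator of $\pi_1(T^2)/\langle c\rangle$ acts as a deck transformation. It induces a homeomorphism $g$ of $A$ that lifts a non-zero power of $f$. We extend $g$ to a closed annulus.

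For the cusp of $A$, write the lifted collar as $S^1\times\R\times[0,\epsilon)$, with the first factor in the class $c$. Since the slope is irrational, the derivative of the $\R$-coordinate along the flow is bounded away from zero near the boundary. The end $E$ lifts to an annulus on which the $\R$-coordinate is bounded, because $B$ is smooth up to its boundary. Flowing for a bounded time therefore identifies the end of $E$ with the end of $S^1\times\{0\}\times(0,\epsilon)$. In this way we attach a circle to $A$, on which $g$ acts as an irrational rotation.

At the other end of $A$ we attach the circle $(\partial\mathbb H^2\setminus\operatorname{Fix}c)/\langle c\rangle$. The map $g$ extends to it by Nielsen theory. Up to sign and integers, its rotation number there is a fractional Dehn twist coefficient. This coefficient is rational by the Nielsen--Thurston classification, see \cite{HKM}.

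The two boundary rotation numbers are thus different. An essential simple closed curve in $A$ cuts off a neighborhood of the cusp of finite area, so it meets its image under every power of $g$. Choose a rational number strictly between the two rotation numbers, and apply Theorem \ref{thm:PB} to the corresponding power and lift of $g$. We obtain a periodic point of $g$ in $A$. It gives a closed orbit in $M\setminus L$ whose homotopy class is conjugate into $\pi_1(T^2)$. In $M$, this orbit is freely homotopic to a power of $e$, so it has finite order. This contradicts the choice of $L$.
\end{proof}

\section{Holomorphic curves in the universal cover}\label{sec:closures}

Fix a generic compatible $J$ on $\R\times M$. Then every somewhere injective curve with nondegenerate asymptotic limits, other than a trivial cylinder, has index at least $1$ \cite{Dr}. Neck orbits in $\P$ are understood with respect to the lift of $J$. The limits of planes that we take below can only break along contractible orbits. Hence the compactness theorem of \cite{BEHWZ} applies to them, even if other orbits of $\lambda$ are degenerate.

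\subsection{Buildings without negative ends}

\begin{lemma}\label{lem:building}
{\rm(i)} A connected genus zero building in $\R\times\Mt$ with one positive end and no negative end has index at least $1$. If its index is $1$, it is a single plane.

{\rm(ii)} If an index-$1$ plane in $\R\times\Mt$ is a $C^\infty_{\rm loc}$-limit of embedded $J$-holomorphic curves, then its asymptotic limit is a neck orbit.
\end{lemma}

\begin{proof}
Let $u$ be a connected curve in $\R\times\Mt$. Its projection to $\R\times M$ is a cover of a somewhere injective curve $w$, say of degree $d$ with $b$ branch points. All asymptotic limits are hyperbolic by Proposition \ref{prop:hyp}, so $\ind(u)=d\,\ind(w)+b$. Thus $\ind(u)\geq1$, unless $u$ is a trivial cylinder over a possibly iterated orbit. Every building as in (i) contains a plane, and (i) follows.

The same formula shows that a plane $P$ of index $1$ is not a multiple cover. In the situation of (ii) it is embedded, since singular points would persist in the approximating curves. By \eqref{eq:adj}, the knot $\zeta_+$ has self-linking number $-1$.

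The asymptotic limit of $P$ is an orbit $\gamma^d$ with $\gamma\in\P$ and $d\mu(\gamma)=2$, and the winding number of $P$ is $1$. If $d=2$, then $\zeta_+$ is a two-strand braid around $\gamma$ with writhe $1$. This gives $\slk(\zeta_+)=4\slk(\gamma)+1$, which is never $-1$. Hence $d=1$ and $\slk(\gamma)=-1$.
\end{proof}

\subsection{Closures}
Let $K\subset\Mt$ be a punctured sphere, embedded in the standard $S^3$. A \emph{closure} of $K$ is a nondegenerate contact form $\widehat\lambda$ for the standard contact structure on $S^3$ that agrees with $\lambda$ on $K$. Closures exist, because the closed orbits contained in $K$ are nondegenerate and the extension can be perturbed outside $K$. The values of $Q$ and $\mu$ on orbits in $K$ are the same in $\Mt$ and in $S^3$. We equip a closure with a compatible $\widehat J$ that is $C^\infty$-close to $J$ over $K$.

\begin{lemma}\label{lem:confine}
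For every $A>0$ there is $R>0$ with the following property. Let $\gamma\in\P$, let $K$ contain the $R$-neighborhood of $\gamma$, and let $\widehat J$ be sufficiently close to $J$ over $K$. Let $u$ be a connected somewhere injective $\widehat J$-holomorphic curve with a positive end at $\gamma$, such that $u^+$ has action at most $A$. Then the projection of $u$ is contained in the $R$-neighborhood of $\gamma$.
\end{lemma}

\begin{proof}
Use the metric $da^2+\widehat\lambda^2+d\widehat\lambda(\cdot,\widehat J\cdot)$. By Stokes' theorem, $\int_ud\widehat\lambda\leq A$, and the part of $u$ over any unit interval of $\R$ has area at most $2A$. By monotonicity there are $r\in(0,1)$ and $c>0$, independent of $K$, such that $u$ has area at least $c$ in every $r$-ball that is centered on $u$ and lies over $K$. Since $\P/G$ is finite, we can fix $\delta>0$ so that the $\delta$-neighborhoods of the orbits in $\P$ are pairwise disjoint. We call these neighborhoods tubes. They have uniformly bounded diameter.

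We claim that there are $\epsilon,R_0>0$ such that the following holds for $\widehat J$ close to $J$. If $(a,x)\in u$, if $K$ contains the $R_0$-ball around $x$, and if the part of $u$ over $(a-1,a+1)$ has $d\widehat\lambda$-area less than $\epsilon$, then $x$ lies in a tube.

Otherwise take a sequence of counterexamples with $\epsilon\to0$, $R_0\to\infty$ and $\widehat J\to J$. After translating by $\R$ and $G$, we may assume that $a=0$ and that the points converge to some $x\in\Mt$. We apply Gromov compactness for currents \cite{Ta}, which needs no genus bound. A subsequence converges to a proper holomorphic subvariety of $(-1,1)\times\Mt$ that has finite area, passes through $(0,x)$, and on which $d\lambda$ vanishes. This subvariety is a union of strips over trajectories, and these trajectories are closed because the area is finite. So $x$ lies on an orbit in $\P$, a contradiction.

Call an interval $[j,j+1]$, $j\in\Z$, \emph{bad} if the part of $u$ over $(j-1,j+2)$ has $d\widehat\lambda$-area at least $\epsilon$. There are at most $3A/\epsilon$ bad intervals. Let $V$ be the $(R-R_0-1)$-neighborhood of $\gamma$. By monotonicity, the points of $u$ over $V$ and over a given bad interval are covered by at most $6A/c$ balls of radius $2r$.

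Suppose that a path in $u$ starts on the end at $\gamma$ and runs over $V$ until it reaches $\partial V$. Between two visits to bad intervals, its projection stays in a single tube. So the projected path stays within a fixed distance of $\gamma$ and of the projections of the balls above. It is therefore a connected set covered by a bounded number of sets of bounded diameter, with bounds independent of $R$. This is impossible for $R$ large.
\end{proof}

\section{The second plane}\label{sec:second}

\begin{prop}\label{prop:second}
Every neck orbit $h\in\P$ is the asymptotic limit of two $J$-holomorphic planes with opposite directions.
\end{prop}

\begin{proof}
Suppose that, up to translation, $P$ is the only plane asymptotic to $h$. Let $T$ be the period of $h$, and let $T_0$ be the smallest period in $\P$. An orbit in $\P$ bounds a compact surface, so it links only finitely many others. Since $\P/G$ is finite, the number
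$$
C_0=\max_{\gamma\in\P}\sum_{\gamma'\in\P}|Q(\gamma,\gamma')|
$$
is finite. Fix an integer
\begin{equation}\label{eq:n}
n>4C_0^2\,T/T_0 .
\end{equation}
Let $R$ be given by Lemma \ref{lem:confine} for $A=nT$. Choose a closure of a punctured sphere $K$ that contains the $3R$-neighborhood of $h$.

\smallskip
{\bf Step 1. Reduction to the closure.} Extend $J|_{\R\times K}$ to $\R\times S^3$, and let $\widehat J_i$ be generic structures converging to this extension. Since $P$ is regular, it deforms to a $\widehat J_i$-holomorphic plane $P_i$. Up to translation, $P_i$ is the only such plane near $P$.

Suppose that infinitely many $\widehat J_i$ admit a further plane asymptotic to $h$. By Lemma \ref{lem:confine}, these planes stay over $K$. A subsequence then converges to a $J$-holomorphic building of index $1$ in $\R\times\Mt$. By Lemma \ref{lem:building} this building is a plane, and it is not a translate of $P$. This contradicts our assumption. We may thus fix a generic $\widehat J$, close to $J$, for which there is exactly one plane asymptotic to $h$. We still call it $P$.

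\smallskip
{\bf Step 2. The operator $N$.} Let $\CC$ be the span of the ECH generators $\alpha$ that do not contain $h$ and satisfy $Q(\alpha,h)=0$. Then $\CC\oplus h\,\CC$ is a subcomplex. For $y\in\CC$, let $Dy$ be the component of $\partial(hy)$ in $\CC$.

The non-trivial curve of a current counted by $D$ satisfies the hypotheses of Lemma \ref{lem:neck}(ii). Either it is $P$, or its direction at $h$ is opposite to that of $P$. In the second case we call it an \emph{opposite curve}. By (E1), the currents containing $P$ contribute the identity. Hence
$$
D=1+N,
$$
where $N$ counts the currents that contain an opposite curve.

Call a generator \emph{local} if all its orbits lie in $K$. These orbits belong to $\P$, so they are hyperbolic and have multiplicity one. Suppose that a current counted by $N$ goes from $h\alpha$ to $\alpha'$, with $\alpha$ and $\alpha'$ local. Let $u$ be its opposite curve. All ends of $u$ are simple. Let $e(u)$ be the number of its ends other than the one at $h$, and let $g$ be its genus.

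Write $\rho^\pm$ for the sum of the rotation numbers of the orbits in $u^\pm$. Then $\slk(\zeta_\pm)=Q(u^\pm,u^\pm)-\rho^\pm$. Since $u$ is embedded and has index $1$, we have
$$
\langle u,u\rangle=-\chi(u)+\rho^+-\rho^-,\qquad 1=-\chi(u)+2(\rho^+-\rho^-).
$$
If $e(u)=0$, the second equation says that $u$ is a plane, which was excluded in Step 1. Therefore
\begin{equation}\label{eq:self}
\langle u,u\rangle=\frac{1-\chi(u)}2=g+\frac{e(u)}2\geq\frac{e(u)}2\geq\frac12 .
\end{equation}
Next, $Q(h\alpha,h\alpha)=Q(\alpha,\alpha)$, and $\langle Z_\gamma,u\rangle\geq0$ for each trivial cylinder $Z_\gamma$ in the current. Expanding $Q$ bilinearly gives
\begin{equation}\label{eq:drop}
Q(\alpha,\alpha)-Q(\alpha',\alpha')\geq\langle u,u\rangle .
\end{equation}

\smallskip
{\bf Step 3. We have $N^n\emptyset=0$.} Otherwise there are generators $\alpha_0=\emptyset,\alpha_1,\dots,\alpha_n$ in $\CC$, and currents from $h\alpha_{j-1}$ to $\alpha_j$ with opposite curves $u_j$. The action of $\alpha_j$ is at most $jT$. Each $u_j$ has a positive end at $h$, so Lemma \ref{lem:confine} shows that all $\alpha_j$ lie in the $R$-neighborhood of $h$. In particular they are local.

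All the curves $u_j$ have the same direction at $h$. If $u_i$ and $u_j$ are translates of each other, we use \eqref{eq:self}, and otherwise we use Lemma \ref{lem:neck}(iii). In both cases $\langle u_i,u_j\rangle\geq\frac12$, so
\begin{equation}\label{eq:lower}
\sum_{i,j=1}^n\langle u_i,u_j\rangle\geq\frac{n^2}2 .
\end{equation}

We now bound the same sum from above. By bilinearity,
$$
\langle u_i,u_j\rangle=\sum_{\gamma\in u_i^+}\langle Z_\gamma,u_j\rangle+\sum_{\gamma\in u_j^-}\langle Z_\gamma,u_i\rangle .
$$
Every orbit $\gamma$ occurring here satisfies $Q(\gamma,h)=0$. Hence $\langle Z_\gamma,u_j\rangle=Q(\gamma,\alpha_{j-1})-Q(\gamma,\alpha_j)$, and the sum over $j$ telescopes:
$$
\sum_{j=1}^n\langle Z_\gamma,u_j\rangle=-Q(\gamma,\alpha_n)\leq C_0 .
$$
For $\gamma=h$ this sum vanishes. Using \eqref{eq:self} and \eqref{eq:drop}, we obtain
$$
\sum_{i,j=1}^n\langle u_i,u_j\rangle\leq C_0\sum_{j=1}^ne(u_j)\leq2C_0\sum_{j=1}^n\langle u_j,u_j\rangle\leq-2C_0\,Q(\alpha_n,\alpha_n).
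$$
The set $\alpha_n$ consists of at most $nT/T_0$ orbits, each with multiplicity one. So the right-hand side is at most $2C_0^2\,nT/T_0$. Together with \eqref{eq:lower}, this contradicts \eqref{eq:n}.

\smallskip
{\bf Step 4. The empty set is a boundary.} Put $y=\sum_{j=0}^{n-1}N^j\emptyset$. By Step 3 we have $Dy=\emptyset$, so
$$
\partial(hy)=\emptyset+hz
$$
for some $z\in\CC$. The generators in $hy$ have action at most $nT$ and lie in the $R$-neighborhood of $h$. By Lemma \ref{lem:confine}, the generators in $z$ are local.

Applying $\partial$ once more gives $Dz=0$, that is, $z=Nz$. If $z\neq0$, choose a generator $\alpha'$ in $z$ that maximizes $Q(\alpha',\alpha')$. It occurs in $N\alpha$ for some generator $\alpha$ in $z$, which contradicts \eqref{eq:self} and \eqref{eq:drop}. Thus $z=0$ and $\partial(hy)=\emptyset$, contrary to (E3).
\end{proof}

From now on, every neck orbit $h\in\P$ comes with its sphere $\Sigma_h$.

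\section{Independence of the spheres}\label{sec:indep}

\begin{prop}\label{prop:indep}
Let $h_1,\dots,h_s\in\P$, with $s\geq1$, be distinct neck orbits with pairwise linking numbers zero. Then $[\Sigma_{h_1}]+\dots+[\Sigma_{h_s}]\neq0$ in $H_2(\Mt;\Z/2)$.
\end{prop}

\begin{proof}
Suppose that these disjoint spheres bound a compact region. Choose a punctured sphere $K$ containing this region in its interior, a closure $\widehat\lambda$, and a generic $\widehat J$ close to $J$. The $2s$ planes are regular, so they persist. The new spheres are disjoint and close to the old ones, and they still bound a region in $K$. Let $\Omega$ be a component of their complement contained in this region.

Let $\CC_0$ be the subcomplex spanned by the generators $\alpha$ with $Q(\alpha,h_j)=0$ for all $j$. Define $U$ using a generic point $z\in\Omega$.

\smallskip
{\bf Step 1. The map $U$ is nilpotent on $\CC_0$.} Let $u$ be the non-trivial curve of a current counted by $U$ between two generators of $\CC_0$. Then $\langle u,Z_{h_j}\rangle=0$, and $\langle u,P\rangle=0$ for each translate $P$ of each of the $2s$ planes. By Lemma \ref{lem:int}, the projection of $u$ avoids all the spheres. It contains $z$, so it lies in $\Omega$.

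Consequently, $U$ strictly decreases the action of the part of a generator that lies in $\overline\Omega$. The compact set $\overline\Omega\subset K$ contains only finitely many closed orbits, and they are hyperbolic. So this partial action takes only finitely many values on generators. Hence $U^n=0$ on $\CC_0$ for some $n\geq1$.

\smallskip
{\bf Step 2. A model form.} We now construct a cycle in $\CC_0$ that is not killed by $U^n$. Let $X\subset\{\pi|z_1|^2\leq1\}\subset\C^2$ be a smooth compact convex domain that is invariant under the standard torus action. Choose it so that $\partial X$ contains
$$
V=\{\pi|z_1|^2=1,\ \pi|z_2|^2\leq n+2\},
$$
and so that the rest of the boundary curve of its moment image is strictly convex. The closed orbits in $V$ are the circles $\{z_2=\text{const}\}$. They have period $1$ and are pairwise unlinked, and the linearized flow along them is the identity in the Seifert framing. All other closed orbits on $\partial X$ have period at least $n+2$.

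The orbits $h_j$ bound disjoint disks and have self-linking number $-1$. By the transverse simplicity of unlinks \cite{El93,BW}, there is a contactomorphism $S^3\cong\partial X$ that identifies them with $s$ of the circles in the interior of $V$. Let $\lambda_+$ be a nondegenerate, $C^\infty$-small conformal perturbation of the form on $\partial X$ that keeps each $h_j$ as an orbit of period $1$. Denote its pairing by $Q_+$, and put $\theta_j=Q_+(h_j,h_j)$. If the perturbation is small enough, then:
\begin{itemize}
\item[(a)] $|\theta_j|<1/(2n)$ for all $j$;
\item[(b)] every simple orbit other than $h_j$ with period at most $n+1$ has linking number zero with $h_j$;
\item[(c)] there is a cycle $x$, with generators of action less than $n+1$, such that $U^n[x]=[\emptyset]$.
\end{itemize}

Property (a) follows from the continuity of rotation numbers. Property (c) follows from (E3), because the perturbed domain lies in an ellipsoid with $na<n+1$. To prove (b), let the perturbation tend to zero along a sequence of counterexamples. A subsequence of the orbits converges to an iterate of a circle in $V$. If this circle is not $h_j$, the linking number is eventually zero. If it is $h_j$, the normalized displacement from $h_j$ converges to a non-zero solution of the linearized flow. Such a solution is constant in the Seifert framing, so the linking number is again eventually zero.

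\smallskip
{\bf Step 3. Transfer to the closure.} Consider a cobordism from a large constant multiple of $\lambda_+$ down to $\widehat\lambda$, in which all $Z_{h_j}$ are holomorphic. Let $\Phi$ be the chain map in (E4). Suppose that $\beta$ occurs in $\Phi\alpha$, for a generator $\alpha$ in $x$, and consider a broken current from $\alpha$ to $\beta$.

The multiplicity of $h_j$ in $\alpha$ is at most $n$, so (b) gives $Q_+(\alpha,h_j)\leq n|\theta_j|$. By Lemma \ref{lem:int}, the pairing with $h_j$ does not increase along any component of the broken current, with one exception. The exception is $Z_{h_j}$ in the cobordism level, which changes the pairing by $-\theta_j$ and has multiplicity at most $n$. Hence
$$
Q(\beta,h_j)\leq2n|\theta_j|<1 .
$$
The left-hand side is a non-negative integer, so it vanishes. Thus $\Phi x$ is a cycle in $\CC_0$. By (c), (E3) and (E4), we have $U^n[\Phi x]\neq0$. This contradicts Step 1.
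\end{proof}

\section{Filling spheres by holomorphic planes}\label{sec:sweep}

\subsection{A model neck}
The following model is a variant of those in \cite{FS,CW}. Write $S^2=\{x^2+y^2+q^2=1\}$, let $\varphi$ be the polar angle of $(x,y)$, and consider on $S^2\times\R\ni(x,y,q,p)$ the form
$$
\lambda_0=(1+p^2)(x\,dy-y\,dx)+q\,dp=(1+p^2)(1-q^2)\,d\varphi+q\,dp .
$$
Along $\{p=0\}$ we have $\lambda_0\wedge d\lambda_0=(1+q^2)\,d\varphi\wedge dq\wedge dp$, so $\lambda_0$ is a contact form near this sphere. Along the sphere, the Reeb vector field is $(\partial_\varphi+2q\,\partial_p)/(1+q^2)$, and the contact planes are spanned by $\partial_q$ and $W=q\,\partial_\varphi-(1-q^2)\,\partial_p$. The equator is a closed orbit with linearized flow $\dot q=2p$, $\dot p=2q$. So it is hyperbolic, with rotation number zero in the Seifert framing.

Define $J_+\partial_q=-W/(1-q^2)$ along the sphere. This is compatible with $d\lambda_0$. It extends smoothly over the poles, since near them it corresponds to the standard complex structure under the projection to the $(x,y)$-plane. A map of the form $(s,t)\mapsto(a(s),\,q(s),\,\varphi=t,\,p=0)$ is $J_+$-holomorphic if and only if
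$$
a'=1-q^2,\qquad q'=-\frac{2q(1-q^2)}{1+q^2}.
$$
The solutions with $0<q<1$ and with $-1<q<0$ extend over $s=-\infty$. They give two embedded planes that are asymptotic to the equator and project to the two open hemispheres. By \eqref{eq:adj}, the equator has self-linking number $-1$, so it is a neck orbit.

By Giroux's flexibility theorem \cite{Gi}, every embedded sphere in a tight contact manifold has, after a $C^0$-small isotopy, a neighborhood contactomorphic to a neighborhood of this model sphere.

\subsection{The moduli space of planes in a cobordism}

\begin{prop}\label{prop:sweep}
Let $S_1,\dots,S_r\subset\Mt$ be disjoint embedded spheres, and let $\G\subset\P$ be a finite set of orbits disjoint from them. Then there are neck orbits $h_1,\dots,h_s\in\P$, where $s\geq0$ and repetitions are allowed, with the following properties.
\begin{itemize}
\item[(i)] $Q(h_i,h_j)=0$ and $Q(h_i,\gamma)=0$ for all $i,j$ and all $\gamma\in\G$.
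\item[(ii)] The cycle $S_1+\dots+S_r+\Sigma_{h_1}+\dots+\Sigma_{h_s}$ is null-homologous modulo $2$ in $\Mt$. It is also null-homologous modulo $2$ in $\Mt\setminus\gamma$, for each $\gamma\in\G$ that is not one of the $h_j$.
\end{itemize}
\end{prop}

\begin{proof}
We may assume that each $S_i$ has a model neighborhood. Choose a finite cover $M'$ of $M$ into which a neighborhood of the spheres and of the orbits in $\G$ embeds. On $M'$ choose a form $\lambda_+=e^g\lambda$, with $g>0$, that is a constant multiple of $\lambda_0$ near each $S_i$ and a constant multiple of $\lambda$ near $\G$. A perturbation vanishing to infinite order along the spheres and along $\G$ makes $\lambda_+$ nondegenerate. For a suitable compatible $J_+$, each $S_i$ consists of a neck orbit $h_i^+$ of $\lambda_+$ and the projections of two $J_+$-holomorphic planes. We call these planes \emph{seeds}.

Consider a cobordism from $\lambda_+$ down to $\lambda$, with $J_+$ and $J$ at its ends, in which $Z_\gamma$ is holomorphic for every $\gamma\in\G$. Choose its almost complex structure generically in the compact part, away from these cylinders. We apply compactness and transversality in $\R\times M'$. All curves below lift to $\R\times\Mt$, and we compute intersections and linking numbers there.

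Let $\mathcal M_i$ be the space of planes in the cobordism asymptotic to $h_i^+$. These planes have index $1$, and they are embedded by \eqref{eq:adj}. By automatic transversality, $\mathcal M_i$ is a one-dimensional manifold. Since $\lk(h_i^+,\gamma)=0$, Lemma \ref{lem:int} shows that the projections of these planes avoid every $\gamma\in\G$.

We describe the ends of $\mathcal M_i$. The cobordism is exact, so each component of a limit building has exactly one positive end. There are two cases.

\smallskip
{\bf Case 1.} The building has an upper level. Its top curve has $h_i^+$ as its only positive end. By Lemma \ref{lem:neck}(ii), this curve is one of the two seeds, and so it is the whole building. Each seed accounts for exactly one end of $\mathcal M_i$, formed by its high translates.

\smallskip
{\bf Case 2.} The top curve $v$ lies in the cobordism and has negative ends. It is somewhere injective and crosses the compact part, so it is regular and $\ind(v)\geq0$. Each negative end is capped by a building in $\R\times\Mt$, and the total index is $1$. By Lemma \ref{lem:building}(i), $v$ is a cylinder of index $0$ and the cap is a single plane. This plane is a limit of embedded curves. So, by Lemma \ref{lem:building}(ii), the negative end of $v$ is a neck orbit $h(v)$.

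\smallskip
By Proposition \ref{prop:second}, exactly two planes $P$ and $P'$ are asymptotic to $h(v)$. The curves $v$, $P$ and $P'$ are regular, and $h(v)$ is simple. By the standard gluing theorem, see for instance \cite[Section 5]{Pa}, each of the buildings $(v,P)$ and $(v,P')$ is the limit of exactly one end of $\mathcal M_i$. So the ends in Case 2 come in pairs, related by exchanging the two planes as in \cite{OS}.

The compactification of $\mathcal M_i$ is therefore a compact one-manifold with boundary. In particular, only finitely many cylinders $v$ occur. We let $h_1,\dots,h_s$ be the orbits $h(v)$, one for each cylinder $v$ and for all $i$.

The positive ends $h_i^+$ lie on disjoint spheres, so they have zero pairing with one another and with the orbits in $\G$. For two distinct cylinders $v,v'$ and for $\gamma\in\G$, Lemma \ref{lem:int} gives
$$
0\leq v\cdot v'\leq-Q(h(v),h(v')),\qquad 0\leq v\cdot Z_\gamma\leq-Q(h(v),\gamma).
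$$
Together with Lemma \ref{lem:neck}(i), this proves (i). It also shows that, if $\gamma\neq h(v)$, the projections of $v$, $P$ and $P'$ avoid $\gamma$.

Each boundary point of the compactification projects to a disk in $\Mt$ with boundary $h_i^+$. Each interval component gives a homotopy, relative to $h_i^+$, between two of these disks. Hence the sum of all the disks is null-homologous modulo $2$. If $\gamma\in\G$ is not one of the $h_j$, all the homotopies avoid $\gamma$. The two seeds add up to $S_i$. The disks of $(v,P)$ and $(v,P')$ add up to $\Sigma_{h(v)}$, since $v$ is counted twice. This proves (ii).
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{main}]
We first show that every $\gamma\in\P$ is a neck orbit, and that it has linking number zero with every other orbit $\gamma'\in\P$. Choose a punctured sphere $K$ containing $\gamma\cup\gamma'$ in its interior. Apply Proposition \ref{prop:sweep} to the components of $\partial K$, with $\G=\{\gamma,\gamma'\}$. Let $\mathcal F$ be the set of orbits that occur an odd number of times among $h_1,\dots,h_s$.

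Suppose that $\gamma$ is not one of the $h_j$, and choose a point $x\in\gamma$. Then
$$
\sum_{h\in\mathcal F}[\Sigma_h]=[\partial K]\quad\text{in }H_2(\Mt\setminus\{x\};\Z/2).
$$
A proper ray starting at $x$ crosses $\partial K$ an odd number of times. So this class is non-zero, and $\mathcal F\neq\emptyset$. But the class vanishes in $H_2(\Mt;\Z/2)$, which contradicts Proposition \ref{prop:indep}. Hence $\gamma$ is one of the $h_j$. Thus $\gamma$ is a neck orbit, and $\lk(\gamma,\gamma')=0$ by Proposition \ref{prop:sweep}(i).

The spheres $\Sigma_h$, $h\in\P$, therefore form a disjoint, locally finite and $G$-invariant family. Let $\Omega$ be a component of their complement. Its closure is not compact, by Proposition \ref{prop:indep} and because $\Mt$ is not compact. Let $\widehat\Omega$ be the simply connected open manifold obtained by capping off the boundary spheres of $\overline\Omega$ with balls.

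We claim that $\widehat\Omega$ is contractible. Otherwise, the sphere theorem gives an embedded sphere $S\subset\Omega$ that is essential in $\widehat\Omega$. By Proposition \ref{prop:sweep}, the sphere $S$ together with some of the $\Sigma_h$ bounds a compact region. This region contains no entire component of the complement of the spheres $\Sigma_h$, since these components are not relatively compact. So it is one of the two sides of $S$ in $\Omega$. Then $S$ is null-homologous in $\widehat\Omega$, and it is null-homotopic by the Hurewicz theorem. This contradiction proves the claim.

We now pass to $M$. A non-trivial element of $G$ that preserves $\Sigma_h$ preserves $h$. It must exchange the two hemispheres, since otherwise it would have a fixed point by Brouwer's theorem. Hence the stabilizer of $\Sigma_h$ has order $1$ or $2$, and $\Sigma_h$ projects to an embedded sphere or to an embedded projective plane. These surfaces are disjoint and are indexed by $\P/G$. Say that $s$ of them are spheres and $m$ are projective planes.

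A tubular neighborhood of a projective plane in the orientable manifold $M$ is a punctured $\RP^3$. Cut $M$ along the spheres, remove these neighborhoods, and cap off all boundary components with balls. We obtain closed connected manifolds $M_1,\dots,M_k$, with $k\geq1$. Their universal covers are the manifolds $\widehat\Omega$, so they are aspherical. Reassembling the pieces gives
$$
M\cong M_1\#\cdots\#M_k\ \#\ (s-k+1)(S^1\times S^2)\ \#\ m\,\RP^3 .
$$
With $l=s-k+1$, the set $\P/G$ has $s+m=k-1+l+m$ elements. Proposition \ref{prop:hyp} and Lemma \ref{lem:neck}(i) give the remaining assertions.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor1} and \ref{cor2}]
If $\pi_1(M)$ is finite, every simple orbit has finite order, and Corollary \ref{cor1} follows from Theorem \ref{thm:two}. If $M$ is irreducible and $\pi_1(M)$ is infinite, then $M$ is aspherical. When the count is finite, Theorem \ref{main} and the uniqueness of the prime decomposition give $k=1$ and $l=m=0$, so the count is zero. Finally, the manifolds in Corollary \ref{cor2} do not have the form required by Theorem \ref{main}(i).
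\end{proof}

\end{document}
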